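# Free boundary minimal surfaces of index one in convex bodies are discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Morse index of an orientable free boundary minimal surface in a strictly convex body of $\mathbb R^3$ is at least its number $b$ of boundary components. We then determine the topology of the surfaces of index one: they are discs. In the round ball we improve the bound to $b+1$ for non-flat surfaces. This proves the index-four conjecture for the critical catenoid in ten of its eleven open cases. The case $b=3$ remains open.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain with outward unit normal $N$. We assume it is *strictly convex*, meaning that the shape operator $S=dN$ is positive definite.

A *free boundary minimal surface* is a smooth minimal immersion $x:\Sigma\to\overline\Omega$ of a compact connected orientable surface, such that $x(\partial\Sigma)\subset\partial\Omega$ and the outward conormal $\eta$ equals $N$. Write $g$ for the genus, $b$ for the number of boundary components, $\nu$ for the unit normal and $A$ for the second fundamental form. The *Morse index* $\operatorname{Ind}\Sigma$ is the largest dimension of a subspace of $H^1(\Sigma)$ on which
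$$Q(u)=\int_\Sigma\big(|\nabla u|^2-|A|^2|u|^2\big)-\int_{\partial\Sigma}\langle S\nu,\nu\rangle|u|^2$$
is negative definite. Complex-valued functions and complex dimension give the same number.

### Previous results

The best general topological lower bound I know of is
$$\operatorname{Ind}\Sigma\ge\tfrac13(2g+b-1).\tag{1}$$
It is due to Sargent [S] and Ambrozio–Carlotto–Sharp [ACS], by the harmonic one-form method of Ros [R]. It leaves two classification problems open.

**Index one.** These are the surfaces produced by one-parameter min-max. Which topologies can they have? Chen, Fraser and Pang [CFP] proved that $g+b\le3$ for even $g$, and $g+b\le4$ for odd $g$. Together with (1), this leaves
$$(g,b)\in\{(0,1),(0,2),(0,3),(1,1),(1,2)\}.$$
In the round ball only the disc occurs [FS].

**Index four in the ball.** The critical catenoid is conjectured to be the only free boundary minimal surface of index four in the unit ball. Tran [T1] proved that an embedded surface of index four has genus zero, and that it is the critical catenoid if $b=2$. As recorded in October 2026 in [T2, §1], the embedded case remained open precisely for $g=0$ and $3\le b\le13$. That paper excludes certain symmetry groups in this range.

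### New results

The first problem has a complete answer.

**Theorem A.** *A free boundary minimal surface of index one in a strictly convex domain of $\mathbb R^3$ is a disc.*

Z. Wang [W] proved that in such a domain the one-parameter min-max free boundary minimal surface is orientable, with index one and multiplicity one. It is therefore always a disc, although the sweepouts may have arbitrary topology.

The main step is the following estimate.

**Theorem B.** *Every free boundary minimal surface in a strictly convex domain of $\mathbb R^3$ satisfies $\operatorname{Ind}\Sigma\ge b$.*

This triples the coefficient of $b$ in (1). It has no genus term, so (1) is still better when $g$ is large compared with $b$.

**Theorem C.** *If $\Sigma$ is a free boundary minimal surface in the unit ball that is not contained in a plane, then*
$$\operatorname{Ind}\Sigma\ge b+1\qquad\text{and}\qquad \operatorname{Ind}\Sigma\ge\frac{\operatorname{Area}\Sigma}{\pi}+\frac12 .$$

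None of these theorems assumes embeddedness or symmetry.

**Corollary D.** *An embedded free boundary minimal surface of index four in the unit ball is either the critical catenoid, or has genus zero and exactly three boundary components.*

So the index-four conjecture holds for $4\le b\le13$. I have not been able to exclude $b=3$, and I do not claim the full conjecture.

### Method and credit

Lee and Yeon [LY] observed that the free boundary condition in a ball can be written in terms of the Weierstrass data without integration, through the geodesic curvature and the curvature-line condition along the boundary. They then studied the Gauss map by counting boundary winding numbers. Their target was the Fraser–Li conjecture, since proved by Parise–Zhu and independently by Chodosh–Gianocca (see [PZ]).

We also work with holomorphic data along the boundary, but in the second variation. For test functions built from holomorphic data, $Q$ is bounded above by a first-order boundary form that depends only on the boundary curves in $\partial\Omega$. A winding number count then produces enough test functions.

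Holomorphic variations and Riemann–Roch are used for index estimates in [MM, F, EM, L]. Our boundary condition is modelled on that of Atiyah–Patodi–Singer [APS]. Section 5 uses Nunes's version [N] of Hersch's balancing argument.

## 2. A boundary formula for the second variation

We write $\langle\ ,\ \rangle$ for the Hermitian product, linear in its first argument.

Let $T$ be the unit tangent of $\partial\Sigma$ for which $(\eta,T)$ is positively oriented. A prime denotes the arclength derivative. Put
$$a=\langle ST,T\rangle,\qquad \beta=\langle ST,\nu\rangle,\qquad c=\langle S\nu,\nu\rangle,\qquad \kappa=\langle\nu',T\rangle .$$
Since $\eta=N$,
$$\eta'=aT+\beta\nu,\qquad \nu'=-\beta\eta+\kappa T.\tag{2}$$
Thus $a$ is the geodesic curvature of $\partial\Sigma$ in $\Sigma$. In the unit ball $a=1$ and $\beta=0$, which are the two conditions of [LY].

A *boundary field* is a section of $T\partial\Omega\otimes\mathbb C$ along $\partial\Sigma$, that is, a complex combination of $\nu$ and $T$. Let $D$ be the covariant derivative of $\partial\Omega$ in the direction $T$, so that
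$$D\nu=\kappa T,\qquad DT=-\kappa\nu .$$
For a real locally constant function $t$ on $\partial\Sigma$, define the Hermitian form
$$B_t(Z)=\int_{\partial\Sigma}\langle -iDZ-tSZ,\,Z\rangle .$$
It is continuous on boundary fields of class $H^{1/2}$.

Let $e_1,e_2$ be a local positive orthonormal frame on $\Sigma$. Since $d\nu$ is symmetric and trace-free, there is a complex function $\mu$ with
$$d\nu(e_1)+i\,d\nu(e_2)=-\mu\,(e_1-ie_2).$$
Then $|A|^2=2|\mu|^2$ and the Gauss curvature is $K=-|\mu|^2$. By (2), $\mu=\kappa+i\beta$ in the frame $(\eta,T)$. At a point where the frame is parallel, the Codazzi equation reads $e_1(\mu)-ie_2(\mu)=0$.

Let $u$ be a complex function and $\omega$ a $(1,0)$-form. Put $p=\omega(e_1)$, so that $\omega(e_2)=ip$. Put $u_j=du(e_j)$ and $p_j=(\nabla_{e_j}\omega)(e_1)$, and define
$$R_1=u_1+iu_2+\mu p,\qquad R_2=p_1+ip_2,\qquad R_3=p_1-ip_2-2\bar\mu u .$$
Rotating the frame through an angle $\alpha$ multiplies $p,\mu,R_1,R_2,R_3$ by $e^{i\alpha},e^{-2i\alpha},e^{-i\alpha},1,e^{2i\alpha}$ respectively. So each $|R_j|$ is globally defined.

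To the pair $\psi=(u,\omega)$ we associate the boundary field
$$Z_\psi=u\,\nu+\omega(T)\,T .$$

**Proposition 1.** *For every pair $\psi=(u,\omega)$ of class $H^1$,*
$$Q(u)=\int_\Sigma\Big(|R_1|^2+\tfrac12|R_2|^2-\tfrac12|R_3|^2\Big)+B_1(Z_\psi).$$

*Proof.* By density we may assume that $\psi$ is smooth. Along the boundary we use the frame $(\eta,T)$. We apply Stokes' theorem three times.

First, the one-form $i\bar u\,du$ gives
$$\int_\Sigma\big(|u_1+iu_2|^2-|\nabla u|^2\big)=\int_{\partial\Sigma}i\bar uu'.\tag{3}$$

Second, write $\nabla e_1=\vartheta\otimes e_2$. Then $d\vartheta=-K\,dA$, and $\vartheta(T)=a$ on the boundary. The one-form $i\bar p\,(dp-i\vartheta p)$ does not depend on the frame, and it gives
$$\int_\Sigma\Big(\tfrac12|p_1+ip_2|^2-\tfrac12|p_1-ip_2|^2+|\mu|^2|p|^2\Big)=\int_{\partial\Sigma}\big(i\bar pp'+a|p|^2\big).\tag{4}$$

Third, the complex vector field $\mu\bar up\,(e_1-ie_2)$ does not depend on the frame. The divergence theorem and the Codazzi equation give
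$$\int_\Sigma\Big(\mu p\,\overline{(u_1+iu_2)}+\mu\bar u\,(p_1-ip_2)\Big)=\int_{\partial\Sigma}\mu\bar up.\tag{5}$$

Add (3), (4) and twice the real part of (5). Completing the squares gives
$$\int_\Sigma\Big(|R_1|^2+\tfrac12|R_2|^2-\tfrac12|R_3|^2-|\nabla u|^2+|A|^2|u|^2\Big)=\int_{\partial\Sigma}W,$$
where
$$W=i\bar uu'+i\bar pp'+a|p|^2+2\operatorname{Re}(\mu\bar up).$$

For $Z=Z_\psi=u\nu+ipT$ we have $DZ=(u'-i\kappa p)\nu+(ip'+\kappa u)T$. Hence
$$\langle-iDZ,Z\rangle=-i\bar uu'-i\bar pp'-2\operatorname{Re}(\kappa\bar up),$$
$$\langle SZ,Z\rangle=c|u|^2+a|p|^2+2\operatorname{Re}(i\beta\bar up).$$
Since $\mu=\kappa+i\beta$, we get $B_1(Z)=-\int_{\partial\Sigma}(W+c|u|^2)$. The formula follows. ∎

Let $\mathcal H$ be the complex vector space of $H^1$ pairs with $R_1=R_2=0$. The equation $R_2=0$ says that $\omega$ is holomorphic, and $R_1=0$ prescribes $\bar\partial u$.

For example, let $\Phi:\Sigma\to\mathbb C^3$ be holomorphic. Pairing it bilinearly with the Gauss map and the Weierstrass form gives the element $(\Phi\cdot\nu,\ \Phi\cdot2x_z\,dz)$ of $\mathcal H$.

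**Corollary 2.** *Suppose $t<1$ on $\partial\Sigma$. If $\mathcal V\subset\mathcal H$ is a subspace on which $B_t(Z_\psi)\le0$, then $\operatorname{Ind}\Sigma\ge\dim_{\mathbb C}\mathcal V$.*

*Proof.* For $\psi=(u,\omega)\in\mathcal V$, Proposition 1 gives
$$Q(u)\le B_1(Z_\psi)\le-\int_{\partial\Sigma}(1-t)\langle SZ_\psi,Z_\psi\rangle .$$
If $Z_\psi=0$, then $\omega$ is holomorphic with zero trace, so $\omega=0$. Then $u$ is holomorphic with zero trace, so $u=0$. Hence $Q(u)<0$ whenever $\psi\ne0$. In particular $\psi\mapsto u$ is injective on $\mathcal V$. ∎

## 3. Counting holomorphic data

Let $\Gamma$ be a component of $\partial\Sigma$. Call a smooth unitary frame $(f_1,f_2)$ of boundary fields on $\Gamma$ *$t$-admissible* if
$$-iDf_j-tSf_j=-\rho_jf_j\qquad(j=1,2)$$
for some functions $\rho_j\ge0$. Its *winding number* $w_\Gamma$ is the degree of $\det(f_1,f_2):\Gamma\to S^1$. Here the determinant is taken in the basis $(\nu,T)$, and $\Gamma$ is oriented by $T$.

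**Proposition 3.** *Suppose each boundary component carries a $t$-admissible frame. Let $\mathcal X$ be a finite-dimensional complex space of smooth boundary fields. Then there is a subspace of $\mathcal H\times\mathcal X$, of dimension at least*
$$b+\sum_\Gamma w_\Gamma+\dim\mathcal X,$$
*whose elements $(\psi,X)$ satisfy $B_t(Z_\psi-X)\le0$.*

*Proof.* **The bundle.** Attach a disc $\Delta_\Gamma$ to each boundary component and extend the metric smoothly. This gives a closed Riemann surface $\widehat\Sigma$ of genus $g$.

Pairs $(u,\omega)$ are sections of $E=\underline{\mathbb C}\oplus\Lambda^{1,0}\Sigma$. The map $\psi\mapsto Z_\psi$ identifies $E|_{\partial\Sigma}$ with the bundle of boundary fields, so $(f_1,f_2)$ is a frame of $E|_\Gamma$. Extend this frame smoothly to a collar of $\Gamma$ in $\Sigma$. Continue it across $\Gamma$ by the standard frame of $\Delta_\Gamma\times\mathbb C^2$. This defines a smooth rank-two bundle $\widehat E$ over $\widehat\Sigma$.

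**Its degree.** We have $\det E=\Lambda^{1,0}\Sigma$. The basis $(\nu,T)$ corresponds to the boundary section $\omega_0$ of this line bundle with $\omega_0(T)=1$.

By Poincaré–Hopf, a generic extension of $\omega_0$ to $\Sigma$ has $-\chi(\Sigma)$ zeros, counted with sign. So a generic extension of $\det(f_1,f_2)\,\omega_0$ has $-\chi(\Sigma)+\sum w_\Gamma$ zeros. This last section extends over the discs without zeros. Therefore
$$\deg\widehat E=2g-2+b+\sum_\Gamma w_\Gamma .$$

**The operator.** In a conformal coordinate $z$, write $\omega=h\,dz$ and compute $\mu$ in the coordinate frame. The equations $R_1=R_2=0$ become $\mathcal D\psi=0$, where
$$\mathcal D(u,\omega)=\big(\bar\partial u+\tfrac12\mu h\,d\bar z,\ \bar\partial\omega\big).$$
This is a complex-linear Cauchy–Riemann operator on $E$.

Define $\widehat{\mathcal D}$ on $\widehat E$ to be $\mathcal D$ over $\Sigma$ and the standard $\bar\partial$ over the discs. It differs from a smooth Cauchy–Riemann operator by a bounded term of order zero, which is compact from $H^1$ to $L^2$. By Riemann–Roch, $\widehat{\mathcal D}:H^1\to L^2$ is Fredholm of complex index
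$$\deg\widehat E+2(1-g)=b+\sum_\Gamma w_\Gamma .$$

Choose, linearly in $X\in\mathcal X$, a smooth pair $\psi_X$ on $\Sigma$ with boundary field $X$. The operator
$$(\sigma,X)\longmapsto\widehat{\mathcal D}\sigma+\mathbf 1_\Sigma\,\mathcal D\psi_X$$
on $H^1(\widehat E)\times\mathcal X$ has index $b+\sum w_\Gamma+\dim\mathcal X$. Its kernel has at least this dimension.

For $(\sigma,X)$ in the kernel, $\psi=\sigma|_\Sigma+\psi_X$ belongs to $\mathcal H$, and $\sigma$ is holomorphic on each disc. The map $(\sigma,X)\mapsto(\psi,X)$ is injective, because holomorphic functions on the discs are determined by their traces.

**The sign.** On $\Gamma$ we have $Z_\psi-X=\varphi_1f_1+\varphi_2f_2$, where each $\varphi_j$ is a holomorphic $H^1$ function on $\Delta_\Gamma$. By admissibility, $\Gamma$ contributes
$$\sum_j\int_\Gamma\big(-i\bar\varphi_j\varphi_j'-\rho_j|\varphi_j|^2\big)$$
to $B_t(Z_\psi-X)$. The orientation of $\Gamma$ is opposite to that of $\partial\Delta_\Gamma$. So (3), applied on the disc, gives
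$$\int_\Gamma-i\bar\varphi_j\varphi_j'=-\int_{\Delta_\Gamma}|\nabla\varphi_j|^2\le0 .$$
Every contribution is therefore nonpositive. ∎

## 4. Proof of Theorem B

**Lemma 4.** *On each boundary component $\Gamma$ there are a number $t\in[0,1)$ and a smooth boundary field $Y$ with $|Y|=1$ and $-iDY=tSY$.*

*Proof.* The elliptic operator $P=-iS^{-1}D$ is self-adjoint for the inner product $\int_\Gamma\langle SY,Z\rangle$. Denote the corresponding norm by $\|\cdot\|$. Thus $P$ has an orthonormal basis of smooth eigenfields.

For $v\in\mathbb R^3$ put $v^\top=v-\langle v,N\rangle N$. Then
$$Dv^\top=-\langle v,N\rangle ST,\qquad\text{so}\qquad Pv^\top=i\langle v,N\rangle T.\tag{6}$$
Summing over an orthonormal basis of $\mathbb R^3$,
$$\sum_v\|Pv^\top\|^2=\int_\Gamma a<\int_\Gamma(a+c)=\sum_v\|v^\top\|^2 .$$
So $P$ has an eigenvalue $t$ with $|t|<1$. Conjugating an eigenfield reverses the sign of its eigenvalue, so we may take $t\ge0$.

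An eigenfield satisfies $(|Y|^2)'=2\operatorname{Re}\langle itSY,Y\rangle=0$. We can therefore normalize it to have $|Y|=1$. ∎

Let $J$ be the complex-linear map with $J\nu=T$ and $JT=-\nu$. It commutes with $D$, and $JS+SJ=(a+c)J$.

With $Y$ as in Lemma 4, put $f_1=Y$ and $f_2=J\bar Y$. If $Y=y_1\nu+y_2T$, then $f_2=-\bar y_2\nu+\bar y_1T$. So the frame is unitary with determinant $1$, and $w_\Gamma=0$. Moreover
$$-iDf_1-tSf_1=0,\qquad -iDf_2-tSf_2=-t(JS+SJ)\bar Y=-t(a+c)f_2 .$$
The frame is therefore $t$-admissible.

Make this choice on every boundary component. Proposition 3 with $\mathcal X=0$ gives a subspace of $\mathcal H$, of dimension at least $b$, on which $B_t(Z_\psi)\le0$. Corollary 2 gives $\operatorname{Ind}\Sigma\ge b$. ∎

## 5. Proof of Theorem A

Suppose $\operatorname{Ind}\Sigma=1$. By Theorem B, $b=1$. We show that $g=0$ by estimating $\int_{\partial\Sigma}(2a+c)$ from both sides. We use two known facts.

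* (Gabard [G].) A compact bordered Riemann surface of genus $g$ with $b$ boundary components has a proper holomorphic map onto the closed unit disc of degree at most $g+b$.
* (See Horn [H].) A closed curve of length less than $2\pi$ on the unit sphere lies in an open hemisphere.

**Lower bound.** Since $x$ is harmonic,
$$\int_{\partial\Sigma}N=\int_\Sigma\Delta x=0.$$
So the single closed curve $N|_{\partial\Sigma}$ lies in no open hemisphere, and its length is at least $2\pi$. By (2) its speed is $\sqrt{a^2+\beta^2}$. Strict convexity gives $\beta^2<ac$, hence $\sqrt{a^2+\beta^2}<a+c/2$. Therefore
$$\int_{\partial\Sigma}(2a+c)>4\pi.\tag{7}$$

**Upper bound.** We first claim that $Q(\phi)\ge0$ for every real $\phi$ vanishing on $\partial\Sigma$.

The coordinates $\nu^1,\nu^2,\nu^3$ of $\nu$ solve $\Delta\nu^k+|A|^2\nu^k=0$, so $Q(\nu^k,\phi)=0$. Also $\sum_kQ(\nu^k)=-\int_{\partial\Sigma}c<0$, so $Q(\nu^k)<0$ for some $k$. If $Q(\phi)<0$, then $\phi$ and this $\nu^k$ would span a negative plane. This proves the claim.

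Let $f$ be Gabard's map, of degree $d\le g+1$. For $|y|<1$, compose $f$ with $z\mapsto(z+y)/(1+\bar yz)$ and then with inverse stereographic projection onto the upper hemisphere. Call the result $F^y=(F^y_1,F^y_2,F^y_3)$.

Let $\phi_1>0$ be the first eigenfunction of $Q$ with respect to $L^2(\Sigma)$, normalized by $\int_\Sigma\phi_1=1$. By dominated convergence,
$$y\longmapsto\int_\Sigma\phi_1\,(F^y_1+iF^y_2)$$
extends to a continuous self-map of the closed disc that is the identity on the circle. So it vanishes at some $y$ with $|y|<1$. Put $F=F^y$.

Since the index is one and $F_1,F_2$ are orthogonal to $\phi_1$, we have $Q(F_1),Q(F_2)\ge0$. Since $F_3$ vanishes on $\partial\Sigma$, the claim gives $Q(F_3)\ge0$. The map $F$ is conformal and covers the hemisphere $d$ times, so
$$0\le\sum_kQ(F_k)=4\pi d-\int_\Sigma|A|^2-\int_{\partial\Sigma}c .$$
By Gauss–Bonnet,
$$\int_\Sigma|A|^2=-2\int_\Sigma K=4\pi(2g-1)+2\int_{\partial\Sigma}a.$$
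Using $d\le g+1$, we obtain
$$\int_{\partial\Sigma}(2a+c)\le4\pi(2-g).\tag{8}$$

Together, (7) and (8) force $g=0$. So $\Sigma$ is a disc. ∎

## 6. The unit ball

Now $N=x$ and $S$ is the identity. For a boundary component $\Gamma$ of length $L$, put
$$\Lambda_\Gamma=\Big\{\frac{2\pi m-\int_\Gamma\kappa}{L}:\ m\in\mathbb Z\Big\},\qquad n_\Gamma=\#\big(\Lambda_\Gamma\cap(-1,1)\big).$$
For $\lambda\in\Lambda_\Gamma$, the field
$$Y_\lambda(s)=\exp\Big(i\lambda s+i\int_0^s\kappa\Big)\,\frac{\nu+iT}{\sqrt2}$$
is periodic. Since $D(\nu+iT)=-i\kappa(\nu+iT)$, we have
$$-iDY_\lambda=\lambda Y_\lambda,\qquad -iD\bar Y_\lambda=-\lambda\bar Y_\lambda .$$
By Fourier series, these fields form an orthogonal basis of the $L^2$ boundary fields on $\Gamma$. Lemma 4 therefore gives $n_\Gamma\ge1$. The points of $\Lambda_\Gamma$ are spaced $2\pi/L$ apart, so also
$$n_\Gamma\ge L/\pi-1.\tag{9}$$

**Proposition 5.** *In the unit ball, $\operatorname{Ind}\Sigma\ge\sum_\Gamma n_\Gamma$.*

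*Proof.* Let $\lambda_-\le\lambda_+$ be the least and greatest elements of $\Lambda_\Gamma\cap(-1,1)$. The unitary frame $(Y_{\lambda_+},\bar Y_{\lambda_-})$ is $t$-admissible whenever $\max|\lambda_\pm|\le t<1$. Its winding number is
$$(\lambda_+-\lambda_-)L/2\pi=n_\Gamma-1.$$
Apply Proposition 3 with $\mathcal X=0$, and then Corollary 2. ∎

This estimate is sharp in the two basic examples. The equatorial disc has $n_\Gamma=1$ and index one. Each boundary circle of the critical catenoid has $L\approx5.24$ and $|\int\kappa|\approx3.47$. So $n_\Gamma=2$ for both circles, and the estimate gives the true index, four.

### Proof of Theorem C

We first show that $\operatorname{Ind}\Sigma\ge b+1$. By Proposition 5 we may assume that $n_\Gamma=1$ for every $\Gamma$. Let $\lambda_\Gamma$ be the only element of $\Lambda_\Gamma\cap(-1,1)$. The extra dimension will come from the identity $\int_{\partial\Sigma}\omega=0$ for holomorphic $\omega$.

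**Step 1: a quadratic form on each boundary curve.** For real boundary fields $Y$ on $\Gamma$, put
$$q_t(Y)=\int_\Gamma\big(|DY|^2-t^2|Y|^2\big).$$
Each $\lambda\in\Lambda_\Gamma$ contributes the eigenvalue $\lambda^2$ twice to the spectrum of $-D^2$. So for $|\lambda_\Gamma|<t<1$, the form $q_t$ has index exactly two and no kernel.

The curve $\Gamma$ lies in no plane through the origin. Otherwise, for some $v\ne0$, the harmonic function $\langle x,v\rangle$ would vanish on $\Gamma$. So would its normal derivative, because $\eta=x$. By unique continuation $\Sigma$ would be planar.

Hence the matrix $\int_\Gamma x\otimes x$ is positive definite. Its trace is $L$, so its two smallest eigenvalues are less than $L/2$. Let $V\subset\mathbb R^3$ be the plane spanned by two corresponding orthogonal eigenvectors. By (6), every nonzero $v\in V$ satisfies
$$q_1(v^\top)=2\int_\Gamma\langle x,v\rangle^2-L|v|^2<0 .$$

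Fix a single $t<1$ so close to $1$ that, on every component, $t>|\lambda_\Gamma|$ and $q_t$ is negative definite on the plane $V^\top=\{v^\top:v\in V\}$. Then $q_t$ is positive definite on the $q_t$-orthogonal complement of $V^\top$.

**Step 2: a positive boundary field.** On each $\Gamma$, let $U$ be the real solution of
$$(-D^2-t^2)U=T.$$
For every $v\in\mathbb R^3$,
$$q_t(U,v^\top)=\int_\Gamma\langle T,v\rangle=0,$$
because $\Gamma$ is closed. Since $U\ne0$, Step 1 gives $\int_\Gamma\langle T,U\rangle=q_t(U)>0$.

Define $\Xi=-iDU+tU$ on all of $\partial\Sigma$. Then $(-iD-t)\Xi=T$. Since $B_t(\Xi)$ is real,
$$B_t(\Xi)=\operatorname{Re}\int_{\partial\Sigma}\langle T,\Xi\rangle=t\int_{\partial\Sigma}\langle T,U\rangle>0.\tag{10}$$
For every $\psi=(u,\omega)\in\mathcal H$, Stokes' theorem gives
$$B_t(Z_\psi,\Xi)=\int_{\partial\Sigma}\langle Z_\psi,T\rangle=\int_{\partial\Sigma}\omega=0.\tag{11}$$

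**Step 3: the count.** The frames $(Y_{\lambda_\Gamma},\bar Y_{\lambda_\Gamma})$ are $t$-admissible and have winding number zero. Apply Proposition 3 with $\mathcal X=\mathbb C\,\Xi$. It gives a space of pairs $(\psi,\tau\Xi)$, of dimension at least $b+1$, on which, by (11),
$$0\ge B_t(Z_\psi-\tau\Xi)=B_t(Z_\psi)+|\tau|^2B_t(\Xi).$$
By (10), $\psi=0$ forces $\tau=0$, and $B_t(Z_\psi)\le0$ throughout. So the $\psi$ form a subspace of $\mathcal H$ of dimension at least $b+1$ to which Corollary 2 applies. Hence $\operatorname{Ind}\Sigma\ge b+1$.

**Step 4: the area bound.** We now drop the assumption $n_\Gamma=1$. Integrating $\Delta|x|^2=4$ gives $\operatorname{Length}\partial\Sigma=2\operatorname{Area}\Sigma$. Proposition 5 and (9) then give
$$\operatorname{Ind}\Sigma\ge\frac2\pi\operatorname{Area}\Sigma-b .$$
Adding $\operatorname{Ind}\Sigma\ge b+1$ and dividing by two completes the proof. ∎

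### Proof of Corollary D

Let $\Sigma$ be embedded of index four. By [T1] it has genus zero. It is not a disc, since by Nitsche's theorem [Ni] a free boundary minimal disc in the ball is equatorial and so has index one. In particular it is not planar.

Theorem C gives $b\le3$, so $b\in\{2,3\}$. If $b=2$, then $\Sigma$ is the critical catenoid by [T1]. ∎
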